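\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Maximal vanishing order without symmetry]{Eigenfunctions of maximal vanishing order on surfaces without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Donnelly and Fefferman showed that a Laplace eigenfunction of frequency $\lambda$ vanishes to order $O(\lambda)$. The known examples attaining this bound come from rotational symmetry. We show that every metric on a closed orientable surface with an elliptic closed geodesic is a smooth limit of conformal metrics attaining the bound, at any prescribed point off the geodesic. It follows that the bound can be improved for all metrics in a $C^2$ neighborhood of a given one if and only if its geodesic flow is Anosov. We also show that the doubling estimate of Donnelly and Fefferman is sharp for a generic metric with an elliptic closed geodesic.
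\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}
Let $M$ be a closed, connected, orientable surface with a smooth metric $g$, and let $e_\lambda$ denote a nonzero real solution of
\[
-\Delta_g e_\lambda=\lambda^2e_\lambda,\qquad \lambda\geq 1.
\]
The vanishing order $\ord_x e_\lambda$ is the degree of the first nonzero term in the Taylor series at $x$. Donnelly and Fefferman \cite{DF} proved, in every dimension, that
\begin{equation}\label{DF}
\ord_x e_\lambda\leq C_*\lambda ,
\end{equation}
with $C_*$ locally uniform in the metric. This follows from their doubling estimate
\begin{equation}\label{doubling}
\|e_\lambda\|_{L^2(B(x,2r))}\leq e^{C\lambda}\|e_\lambda\|_{L^2(B(x,r))},
\end{equation}
which underlies much of the later work on nodal sets (see \cite{LM}).

Both bounds are attained by the highest weight spherical harmonics at the poles of the round sphere. Laurent and L\'eautaud \cite{LL}, following ideas of Lebeau and Allibert, give precise results of the same kind at the poles of surfaces of revolution. In these examples a circle action fixes $x$, and an eigenfunction of angular momentum $m$ is forced to vanish there to order $m$. To our knowledge, no other mechanism for attaining \eqref{DF} on a surface has been found. The question of when these bounds are achieved is discussed by Zelditch in \cite[\S1.6]{Ze}. To make it precise, set
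\[
\nu(g,x):=\limsup_{\lambda\to\infty}\ \max_{e_\lambda}\frac{\ord_x e_\lambda}{\lambda}.
\]
One then asks what the condition $\nu(g,x)>0$ requires of the geometry.

Several results suggest that it requires a great deal. For a generic metric no eigenfunction vanishes to order two anywhere, by a theorem of Uhlenbeck \cite{Uh}. Hezari \cite{He} improved \eqref{DF} along a density one subsequence when the geodesic flow is ergodic. When the flow is Anosov, Dyatlov, Jin and Nonnenmacher \cite{DJN} showed that normalized eigenfunctions have mass bounded below on each open set, and this gives $\nu(g,x)=0$ (see \S\ref{S:generic}).

We show that no symmetry or integrability is needed. Call a primitive closed geodesic \emph{elliptic} if the eigenvalues of its linearized Poincar\'e map are not real. Such a geodesic may have self-intersections. It persists under perturbation, so the set $\cE$ of metrics which have one is open.

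\begin{theorem}\label{T:main}
Suppose that $(M,g_0)$ has an elliptic closed geodesic $\gamma$, and let $x_0\in M\setminus\gamma$. Then there is a constant $c>0$ such that every $C^\infty$ neighborhood of $g_0$ contains a smooth metric $g$, conformal to $g_0$, with eigenfunctions satisfying
\begin{equation}\label{mainbound}
\ord_{x_0}e_{\lambda_j}\geq c\lambda_j,\qquad \lambda_j\to\infty .
\end{equation}
The constant $c$ is locally uniform in $g_0$.
\end{theorem}

Every conformal class meets $\cE$, since a suitable cap of revolution can be inserted in a coordinate disc. If $\cK$ denotes the Gauss curvature, the condition $d\cK\wedge d|\nabla\cK|^2\neq0$ at $x_0$ is open and dense in the class, and it excludes Killing fields near $x_0$. Hence \eqref{DF} is attained in every conformal class, at a point with no local continuous symmetry.

Together with the work of Contreras and Mazzucchelli \cite{CM}, the theorem determines the $C^2$ closure of the set of metrics attaining \eqref{DF} at $x_0$.

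\begin{corollary}\label{C:anosov}
Fix $x_0\in M$. A smooth metric on $M$ is a $C^2$ limit of smooth metrics $g$ with $\nu(g,x_0)>0$ if and only if its geodesic flow is not Anosov. In particular, such metrics $g$ are $C^2$ dense on the sphere and on the torus.
\end{corollary}

By Uhlenbeck's theorem, density cannot be improved to genericity in Theorem \ref{T:main}. For the doubling estimate it can.

\begin{theorem}\label{T:generic}
For every $g$ in a $C^\infty$ residual subset of $\cE$, there is a dense set of points $x\in M$ with the following property. There exist $c,r_0>0$ and eigenfunctions with $\lambda_j\to\infty$ such that
\begin{equation}\label{genericdoubling}
\|e_{\lambda_j}\|_{L^2(B(x,2r))}> e^{c\lambda_j}\|e_{\lambda_j}\|_{L^2(B(x,r))},\qquad 1/j\leq r\leq r_0 .
\end{equation}
\end{theorem}

These results concern smooth metrics in two dimensions. We do not decide whether \eqref{DF} can be attained without symmetry by a real analytic metric.

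The eigenfunctions in Theorem \ref{T:main} have three layers. The largest is a Gaussian beam on $\gamma$. Three much weaker beams leave $\gamma$, surround $x_0$, and return to $\gamma$. Where a solution is not too small, a small change of the metric acts as a source, and sources on the weak beams let us cancel $c\lambda$ Taylor coefficients of the third layer at $x_0$. We add one frequency at a time while preserving the earlier ones exactly. Metrics with infinitely many specially behaved eigenfunctions have been built for other purposes in \cite{BLS}, \cite{CP} and \cite{OA}. The tools we borrow are Gaussian beams \cite{BL}, \cite{Ra1}, \cite{Ra2}, the quantitative Runge approximation argument of R\"uland and Salo \cite{RS}, and monotone motion of eigenvalues, in the spirit of Hassell \cite{Ha}.

In \S\ref{S:reductions} we reduce Theorem \ref{T:main} to a statement at a single frequency. In \S\ref{S:pole} we show that jets of order $c\lambda$ can be matched at a cost which is only polynomial in $\lambda$, and \S\ref{S:single} uses this to prove the single frequency statement. Corollary \ref{C:anosov} and Theorem \ref{T:generic} are proved in \S\ref{S:generic}.

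\subsection*{Notation}
Functions are real valued, apart from the beams and the auxiliary solutions in \S\ref{S:pole}. We write $\|\cdot\|_X$ for the norm of $L^2(X)$ and omit $X$ when $X=M$. The constants $C$ and those implicit in $\lesssim$ are independent of $\lambda$. They may depend on the metric and on other data fixed before $\lambda$ is taken large. The distance to $\gamma$ is denoted by $d_\gamma$.

\section{Preliminary reductions}\label{S:reductions}
For $g$ near $g_0$, take an isothermal coordinate $z$ centered at $x_0$, depending continuously on $g$, so that $g=q|dz|^2$ and $q(0)=1$. Let $D_r=\{|z|<r\}$. The elliptic geodesic of $g_0$ continues to one of $g$, still called $\gamma$. We fix $R>0$ and a neighborhood $\cU$ of $g_0$ such that, for $g\in\cU$, the disc $\overline{D_{2R}}$ misses $\gamma$, the bound \eqref{DF} holds with one constant $C_*$, and
\begin{equation}\label{qbounds}
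\tfrac12<q<2,\qquad |z||\nabla q|<q\qquad\text{on }\overline{D_{2R}}.
\end{equation}
The weak beams will follow the geodesics in the next lemma.

\begin{lemma}\label{L:triangle}
After shrinking $\cU$, there is an $r_1>0$ such that every $g\in\cU$ has geodesic segments $\sigma_1,\sigma_2,\sigma_3$ with these properties.
\begin{enumerate}
\item Each $\sigma_i$ misses $\overline{D_{2r_1}}$ and has its endpoints on $\gamma$, where it is transverse to $\gamma$.
\item The union of the $\sigma_i$ contains the boundary of a domain $\Omega$ with $\overline{D_{2r_1}}\subset\Omega\Subset D_R$.
\item Two branches of this union through the same point of $\overline{D_R}$ are transverse.
\end{enumerate}
\end{lemma}

\begin{proof}
The properties persist under small changes of the metric, so we may take $g=g_0$. Let $O^+$ and $O^-$ be the open sets of unit vectors whose geodesics cross $\gamma$ transversally at some positive time and at some negative time, respectively. A shortest path from $x_0$ to $\gamma$ gives a vector $\xi_0\in O^+$ at $x_0$. A vector in $O^+$ which is recurrent in negative time lies in $O^-$. By Poincar\'e recurrence, $O^+\setminus O^-$ therefore has measure zero. The vectors whose complete geodesics pass through $x_0$ also form a null set.

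Take a small, thin geodesic triangle in $D_R$, with $x_0$ in its interior and all three sides nearly parallel to $\xi_0$. After moving the sides slightly, they lie on three different complete geodesics, each of which misses $x_0$ and meets $\gamma$ in both directions. Extend each side both ways until it first meets $\gamma$. This gives (1) and (2) for small $r_1$. Two tangent branches would belong to the same $\sigma_i$, which would then close up without meeting $\gamma$. This proves (3).
\end{proof}

We set $c=r_1/8$ and $\Gamma=\gamma\cup\sigma_1\cup\sigma_2\cup\sigma_3$. Given numbers $\lambda_1,\dots,\lambda_J\geq1$ with
\begin{equation}\label{lacunary}
c\lambda_1\geq2,\qquad c\lambda_{j+1}>2C_*\lambda_j,
\end{equation}
we say that $g\in\cU$ \emph{realizes} them if, for each $j$, it has an eigenfunction of frequency exactly $\lambda_j$ vanishing to order at least $c\lambda_j$ at $x_0$. The following lemma restores this property after a perturbation.

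\begin{lemma}\label{L:persist}
Suppose $g$ realizes $\lambda_1,\dots,\lambda_J$. There are an integer $k$, a finite list $\varphi=(\varphi_1,\dots,\varphi_I)$ of functions in $C_c^\infty(M\setminus\Gamma)$, and a smooth map $\tau$ from a neighborhood of $0$ in $H^k(M)$ to $\RR^I$, with $\tau(0)=0$, such that
\[
(1+a+\tau(a)\cdot\varphi)\,g
\]
realizes $\lambda_1,\dots,\lambda_J$ for all small smooth $a$. Moreover, $|d\tau(0)a|\lesssim\|a\|_{L^1}$ when $a$ vanishes on $D_R$.
\end{lemma}

We also need to know that a wave cannot stay near $\gamma$ while avoiding a tube of width comparable to $\lambda^{-1/2}$.

\begin{lemma}\label{L:observe}
For $g\in\cU$, there are $L,d_0,C>0$ such that, for large $\lambda$ and all $w\in H^2(M)$,
\[
\|w\|\leq\lambda^C\Big(\|(\Delta_g+\lambda^2)w\|+\|w\|_{\{d_\gamma\leq L\lambda^{-1/2}\}}+\|w\|_{\{d_\gamma\geq d_0\}}\Big).
\]
\end{lemma}

Both lemmas are proved at the end of this section. Write
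\[
T_0=\{d_\gamma\leq 2L\lambda^{-1/2}\},
\]
and call $\gamma$ \emph{irrational} if the eigenvalues of its Poincar\'e map are not roots of unity. The statement at a single frequency is as follows.

\begin{proposition}\label{P:single}
Let $g\in\cU$ and suppose that $\gamma$ is irrational. There is an unbounded set $\Lambda\subset[1,\infty)$ with the following property. Fix $C_0>0$, an integer $l\geq2$, functions $\varphi_1,\dots,\varphi_I\in C_c^\infty(M\setminus\Gamma)$, and a bounded set $\mathcal B\subset C^\infty(M)$ of functions vanishing on a common neighborhood of $\gamma$. Let $\lambda\in\Lambda$ be sufficiently large, and suppose that $W\in\mathcal B$ and $\kappa\in[0,1]$ satisfy
\begin{equation}\label{gap}
\big\|(\Delta_g+\lambda^2+W+\kappa\mathbf 1_{T_0})^{-1}\big\|_{L^2\to L^2}\leq\lambda^{C_0}.
\end{equation}
Then for $p\in\RR^I$ with $|p|\leq\lambda^{-C_0-1}$, there are smooth functions $V_p$ and $u_p\not\equiv0$ such that
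\[
(\Delta_g+\lambda^2+W+p\cdot\varphi+V_p)u_p=0,\qquad \ord_{x_0}u_p\geq \lambda r_1/7 .
\]
Moreover, $\|V_p\|_{C^l}\leq\lambda^{-l}$ and $p\mapsto V_p$ is continuous into $C^l(M)$.
\end{proposition}

\subsection{Proof of Theorem \ref{T:main}}
The inductive step is the following claim. If $g$ realizes $\lambda_1,\dots,\lambda_J$, where $J\geq0$, then every neighborhood of $g$ contains a conformal metric realizing $\lambda_1,\dots,\lambda_J,\mu$ for some $\mu$.

We first arrange that $\gamma$ is irrational. Take Fermi coordinates $(s,y)$ near a simple point of $\gamma$, and let $a=\epsilon y^2\zeta$, with $\zeta\geq0$ a bump function there. For the metric in Lemma \ref{L:persist}, $\gamma$ is still a unit speed geodesic, and the curvature along it changes by $-\epsilon\zeta$. By Sturm comparison, the rotation angle of the Poincar\'e map is strictly monotone for small $\epsilon$. So $\gamma$ is irrational for arbitrarily small values of $\epsilon$. We rename this metric $g$ and apply Lemmas \ref{L:persist} and \ref{L:observe} to it.

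Choose a smooth $0\leq\beta\leq1$ which equals $1$ near $\gamma$ and is supported in $\{d_\gamma<d_0\}\setminus\supp\varphi$. We take its support so thin that $|(d\tau(0)\beta)\cdot\varphi|\leq1/4$. For large $\lambda\in\Lambda$ and $\kappa\in[0,1]$, put
\[
\mu^2=\lambda^2+\kappa,\qquad a_\kappa=-\kappa\mu^{-2}\beta,\qquad
W_\kappa=\kappa(1-\beta)+\mu^2\tau(a_\kappa)\cdot\varphi,
\]
so that
\begin{equation}\label{conformal}
\lambda^2+W_\kappa=\mu^2(1+a_\kappa+\tau(a_\kappa)\cdot\varphi).
\end{equation}
The $W_\kappa$ are bounded in $C^\infty$ and vanish on a fixed neighborhood of $\gamma$. Since $\partial_\kappa(\mu^2\tau(a_\kappa))=-d\tau(0)\beta+O(\lambda^{-2})$, we have
\begin{equation}\label{monotone}
\partial_\kappa W_\kappa\geq\tfrac12(1-\beta),\qquad |W_\kappa|\leq2(1-\beta).
\end{equation}

The ordered eigenvalues $E_n(\kappa)$ of $\Delta_g+\lambda^2+W_\kappa+\kappa\mathbf 1_{T_0}$ are therefore Lipschitz and nondecreasing. For almost every $\kappa$, there is a corresponding normalized eigenfunction $w$ with
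\[
E_n'(\kappa)=\int_M(\partial_\kappa W_\kappa+\mathbf 1_{T_0})w^2 .
\]
If $|E_n(\kappa)|\leq1$, then \eqref{monotone} and Lemma \ref{L:observe}, used at frequency $(\lambda^2-E_n)^{1/2}$, give $E_n'(\kappa)\geq\lambda^{-C}$. Hence the set where $|E_n|\leq\lambda^{-C-3}$ has measure at most $2\lambda^{-3}$. By Weyl's law, this set is nonempty for only $O(\lambda^2)$ indices $n$. We can thus choose $\kappa$ so that \eqref{gap} holds with $W=W_\kappa$ and $C_0=C+3$.

Apply Proposition \ref{P:single} with any $l\geq\max(k,C_0+2)$. The map
\[
p\longmapsto\mu^2\big(\tau(a_\kappa+\mu^{-2}V_p)-\tau(a_\kappa)\big)
\]
is continuous and of size $O(\lambda^{-l})$ on the ball $|p|\leq\lambda^{-C_0-1}$. By Brouwer's theorem it has a fixed point $p$. Set $a=a_\kappa+\mu^{-2}V_p$. Then \eqref{conformal} gives
\[
\lambda^2+W_\kappa+p\cdot\varphi+V_p=\mu^2(1+a+\tau(a)\cdot\varphi).
\]
Since $\dim M=2$, this says that $u_p$ is an eigenfunction of frequency $\mu$ for $(1+a+\tau(a)\cdot\varphi)g$. It vanishes to order at least $\lambda r_1/7\geq c\mu$. The same metric realizes the earlier frequencies by Lemma \ref{L:persist}, and it differs from $g$ by $O(\lambda^{-2})$ in $C^l$. As $l$ and then $\lambda$ can be taken arbitrarily large, the claim follows.

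Now apply the claim repeatedly, starting from $g_0$. Choose the changes so small that the metrics $g_J$ converge in $C^\infty$ to a metric $g$ in the prescribed neighborhood. For fixed $j$ and $J\geq j$, take a normalized eigenfunction of $g_J$ with frequency $\lambda_j$ and vanishing order at least $c\lambda_j$. By elliptic estimates, a subsequence converges in $C^\infty$ as $J\to\infty$. The limit is an eigenfunction of $g$ satisfying \eqref{mainbound}. The argument gives the same $c$ for every starting metric in $\cU$. \qed

\subsection{Proof of Lemma \ref{L:persist}}
Let $u_j$ be the given eigenfunctions, $m_j=\ord_{x_0}u_j$, and $P_j=\Delta_g+\lambda_j^2$. By \eqref{DF} and \eqref{lacunary}, the $m_j$ are strictly increasing. Take $k\geq m_J+2$ and set
\[
X_j=\{v\in H^{k+2}:\ord_{x_0}v\geq m_j\},\qquad Y_j=\{f\in H^k:\ord_{x_0}f\geq m_j-2\}.
\]
Each $P_j:X_j\to Y_j$ is Fredholm. We will apply the implicit function theorem to the smooth map
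\begin{equation}\label{Fmap}
H^k\times\textstyle\prod X_j\ni(a,v)\longmapsto\big(P_jv_j+\lambda_j^2av_j\big)_j\in\prod Y_j
\end{equation}
at $(0,u)$. The point is to show that variations of $a$ supported off $\Gamma$ span the cokernel of $\prod P_j$.

A functional on $Y_j$ which annihilates $P_jX_j$ extends to a distribution $w_j$ such that $P_jw_j$ is a combination of derivatives of $\delta_{x_0}$ of order less than $m_j$. If $w_j$ is supported at $x_0$, it has order less than $m_j-2$, and the functional is zero. Since $\Gamma$ is nowhere dense, it suffices to prove that
\begin{equation}\label{relation}
\sum_j\lambda_j^2u_jw_j=0\quad\text{on }M\setminus\{x_0\}
\end{equation}
forces every $w_j$ to vanish on $M\setminus\{x_0\}$.

After changing $w_j$ by a distribution supported at $x_0$, we may assume that $P_jw_j$ involves only the pure derivatives $\partial_z^n\delta$ and $\partial_{\bar z}^n\delta$. By the Hadamard expansion of the fundamental solution, either $w_j$ is smooth, or, with $r=|z|$ and $A_j\neq0$,
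\[
w_j=A_j\log r+O(1)\quad\text{or}\quad w_j=\re(A_jz^{-n_j})+o(r^{-n_j}),\quad 1\leq n_j<m_j .
\]
Put $n_j=0$ in the logarithmic case. We also have $u_j=\re(B_jz^{m_j})+O(r^{m_j+1})$ with $B_j\neq0$.

Suppose that some $w_j$ is singular, and let $d$ be the least value of $m_j-n_j$ over the singular indices. The sum $S$ of the terms of \eqref{relation} with singular indices is smooth, since the other terms are. As $S=O(r^d|\log r|)$, Taylor's theorem gives $S=r^dT(\theta)+O(r^{d+1})$, where $T$ is a trigonometric polynomial of degree at most $d$. At most one logarithmic index can attain $d$, because the $m_j$ are distinct. It would leave an uncancelled term of size $r^d\log r$, so none does. The largest index $j$ attaining $d$ then contributes to $T$ the angular frequency
\[
m_j+n_j=2m_j-d>d,
\]
and the other indices contribute only lower frequencies. This is a contradiction.

Thus every $w_j$ is smooth and $P_jw_j=0$. If $w_j\neq0$, then \eqref{DF} gives
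\[
c\lambda_j\leq\ord_{x_0}(u_jw_j)\leq2C_*\lambda_j .
\]
These intervals are disjoint by \eqref{lacunary}, so \eqref{relation} forces all the $w_j$ to vanish.

We can therefore choose $\varphi_i\in C_c^\infty(M\setminus\Gamma)$ such that the vectors $(\lambda_j^2\varphi_iu_j)_j$ give a basis of the cokernel. Replace $a$ by $a+\tau\cdot\varphi$ in \eqref{Fmap}, and restrict $v-u$ to a closed complement of the kernel of $\prod P_j$. The implicit function theorem gives a zero $(\tau,v)$ depending smoothly on $a$, with each $v_j$ close to $u_j$ and hence nonzero. The components of $d\tau(0)$ are pairings with sums as in \eqref{relation}. These are smooth off $x_0$, which gives the last assertion. \qed

\subsection{Proof of Lemma \ref{L:observe}}
We construct a convex function near $\gamma$ which blows up along it. Since $\gamma$ is elliptic, the Jacobi equation $J''+\cK J=0$ has a complex solution with $|J|$ periodic and $\im(\bar JJ')\neq0$. Its real part vanishes infinitely often. By Sturm comparison, the top periodic eigenvalue $\mu_1$ of $\partial_s^2+\cK$ is therefore positive. Let $\eta>0$ be a corresponding eigenfunction.

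In Fermi coordinates $(s,y)$ on the immersed tube about $\gamma$, the metric is $dy^2+(1-\cK(s)y^2+O(y^3))ds^2$. Put $t=y/\eta(s)$. In the coordinates $(s,t)$, a direct calculation gives
\[
\Hess t\,(\partial_s,\partial_s)=-\big(\cK+\eta''/\eta\big)t+O(t^2)=-\mu_1t+O(t^2),
\]
and the other components of $\Hess t$ are bounded. Hence, for a large constant $b$ and small $t\neq0$,
\[
\Hess|t|^{-b}=b|t|^{-b-2}\big((b+1)dt^2-t\Hess t\big)\gtrsim|t|^{-b-2}(dt^2+t^2ds^2).
\]
Multiply $|t|^{-b}$ by a cutoff to small $t$, and sum over the sheets of the tube above each point of $M$. The cutoff adds only bounded terms to the Hessian. For some $d_1>0$, the resulting function $F$ thus satisfies
\[
F\approx d_\gamma^{-b},\qquad|\nabla^jF|\lesssim d_\gamma^{-j}F,\qquad\Hess F\gtrsim Fg\qquad\text{on }\{0<d_\gamma<d_1\}.
\]

Suppose first that $w$ is supported in $\{L_1\lambda^{-1/2}<d_\gamma<d_1\}$, and let $f=(\Delta_g+\lambda^2)w$. Integration by parts gives the Rellich--Morawetz and energy identities
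\begin{align*}
2\int\Hess F(\nabla w,\nabla w)&=\frac12\int w^2\Delta_g^2F-\int f\big(2\langle\nabla F,\nabla w\rangle+w\Delta_gF\big),\\
\lambda^2\int Fw^2&=\int F|\nabla w|^2-\frac12\int w^2\Delta_gF+\int Ffw .
\end{align*}
On the support of $w$, we have $|\Delta_g^2F|\lesssim L_1^{-4}\lambda^2F$ and $|\Delta_gF|\lesssim\lambda F$. For large $L_1$ the terms containing $w^2$ on the right can be absorbed, and Cauchy--Schwarz yields
\[
\int F(|\nabla w|^2+\lambda^2w^2)\lesssim\lambda\int Ff^2 .
\]
Since $1\lesssim F\lesssim\lambda^{b/2}$ there, we obtain $\|w\|\leq\lambda^C\|f\|$.

For general $w$, apply this to $\zeta w$, where $\zeta$ is a cutoff supported in the region above and equal to $1$ on $\{2L_1\lambda^{-1/2}\leq d_\gamma\leq d_1/2\}$. Caccioppoli's inequality bounds $[\Delta_g,\zeta]w$ and gives the lemma with $L=3L_1$ and $d_0=d_1/4$. \qed

\section{Solutions with a zero or a pole}\label{S:pole}
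In this section $q$ is any smooth function satisfying \eqref{qbounds}, and $\Delta_0$ is the flat Laplacian. We study complex solutions of
\begin{equation}\label{flat}
(\Delta_0+\lambda^2q)w=0
\end{equation}
by convexity arguments of the kind used by Kato \cite{Ka} and by Garofalo and Lin \cite{GL}. With $z=e^{-t+i\theta}$, the equation becomes
\[
w_{tt}+w_{\theta\theta}+Qw=0,\qquad Q=\lambda^2e^{-2t}q,\qquad Q\leq-Q_t\leq3Q .
\]
Define
\[
H=\int|w|^2\,d\theta,\qquad E=\int\big(|w_\theta|^2-|w_t|^2-Q|w|^2\big)\,d\theta,\qquad N=\frac{H'}{2H},
\]
the last wherever $H>0$. Differentiation and Cauchy--Schwarz give
\begin{equation}\label{ode}
E'=-\int Q_t|w|^2\,d\theta,\qquad \frac12H''=E+2\int|w_t|^2\,d\theta,\qquad N'\geq\frac EH .
\end{equation}
In particular, $E$ is nondecreasing. If $w$ is smooth at the origin, then $E(\infty)=0$.

\begin{lemma}\label{L:zero}
If $w$ solves \eqref{flat} in $D_R$ and $\ord_0w=m\geq1$, then
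\[
\|w\|_{D_r}\leq(r/r')^{m/2}\|w\|_{D_{r'}},\qquad 0<r\leq r'\leq\min(R,m/(3\lambda)).
\]
\end{lemma}

\begin{proof}
We have $N(t)\to-m$ as $t\to\infty$. On any half line where $N\leq-m/2$, the first identity in \eqref{ode} gives
\[
-E(t)\leq6\lambda^2e^{-2t}\int_t^\infty H\leq 6m^{-1}\lambda^2e^{-2t}H(t).
\]
Hence $N(t)\leq-m+3\lambda^2e^{-2t}/m$ there. This is at most $-2m/3$ when $e^{-t}\leq m/(3\lambda)$. By continuity, $N\leq-m/2$ throughout the stated range. So $e^{mt}H(t)$ is nonincreasing, and integration gives the lemma.
\end{proof}

The next lemma is the main estimate. It shows that the exponential growth caused by a pole of order at most $\lambda r_1/7$ stays inside $D_{r_1}$.

\begin{lemma}\label{L:pole}
Let $w$ be smooth and solve \eqref{flat} on $\overline{D_R}\setminus\{0\}$. Suppose that $w=O(|z|^{-m})$, where $1\leq m\leq\lambda r_1/7$. Then
\[
\|w\|_{D_R\setminus D_{r_1}}\lesssim\|\partial_rw\|_{\partial D_R}+\lambda\|w\|_{\partial D_R},
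\]
with a constant depending only on $R$ and $r_1$.
\end{lemma}

\begin{proof}
Put $t_0=-\log R$ and $t_1=-\log r_1$. We claim that
\begin{equation}\label{alternative}
t\in[t_0,t_1]\ \text{ and }\ E(t)\geq0\quad\Longrightarrow\quad H'(t)\leq0 .
\end{equation}
Suppose that this fails at $t_*$. By \eqref{ode}, on $[t_*,\infty)$ we have $E\geq0$, and $N$ is positive and nondecreasing. Since $H=O(e^{2mt})$, it follows that $N\leq m$. Thus $H(t')\geq e^{-2m(t-t')}H(t)$ for $t_*\leq t'\leq t$. For $t\geq t_1+1/2$, we obtain
\[
E(t)\geq\frac{\lambda^2e^{-2t}}2\int_{t-1/(2m)}^tH(t')\,dt'\geq\frac{\lambda^2e^{-2t}}{8m}H(t).
\]
Integrating $N'\geq E/H$ gives
\[
m\geq\int_{t_1+1/2}^\infty\frac{\lambda^2e^{-2t}}{8m}\,dt=\frac{\lambda^2r_1^2}{16em}.
\]
As $16e<49$, this contradicts the bound on $m$ and proves \eqref{alternative}.

Let $A=\int(|w_t|^2+\lambda^2|w|^2)\,d\theta$, evaluated at $t_0$. Then $E\geq E(t_0)\geq-CA$. Choose $t_2\in[t_0,t_1]$ with $E\leq0$ on $(t_0,t_2)$ and $E\geq0$ on $(t_2,t_1)$. The first identity in \eqref{ode} gives $\int_{t_0}^{t_2}H\lesssim A$. If $t_2<t_1$, then $H$ is nonincreasing on $[t_2,t_1]$ by \eqref{alternative}. Moreover, $H'(t_2)\leq0$ and $H''\geq-2CA$, so Taylor's formula about $t_2$ gives
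\[
H(t_2)\leq H(t_0)+CA(t_2-t_0)^2\lesssim A .
\]
Therefore $\int_{t_0}^{t_1}H\lesssim A$ in all cases.
\end{proof}

By duality, the jet of a solution on a small disc can be matched by a solution on a large one.

\begin{lemma}\label{L:jet}
Let $m=\lfloor\lambda r_1/7\rfloor\geq1$. For every real solution $v\in L^2(D_{2r_1})$ of \eqref{flat}, there is a real solution $U$ in $D_R$ with
\[
\ord_0(U-v)>m,\qquad\|U\|_{D_R}\lesssim\lambda\|v\|_{D_{2r_1}} .
\]
The function $U$ is linear in $v$. For fixed $\lambda$, it depends continuously on $q\in C^\infty$ and on the $m$-jet of $v$ at $0$.
\end{lemma}

\begin{proof}
For a solution $U$ on $\overline{D_R}$, put $\phi=(\partial_rU-i\lambda U)|_{\partial D_R}$. Green's formula gives $\im\int_{\partial D_R}\bar U\partial_rU=0$, and hence
\[
\|\phi\|^2_{\partial D_R}=\|\partial_rU\|^2_{\partial D_R}+\lambda^2\|U\|^2_{\partial D_R}.
\]
Integrating the first identity in \eqref{ode} over $[-\log R,\infty)$ now gives
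\begin{equation}\label{impedance}
\lambda\|U\|_{D_R}\lesssim\|\phi\|_{\partial D_R}.
\end{equation}
By the Fredholm alternative, this boundary problem is uniquely solvable.

For $\alpha\in\CC^{2m+1}$, consider the distribution
\[
\ell_\alpha(f)=\alpha_0f(0)+\sum_{j=1}^m\big(\alpha_j\partial_z^jf(0)+\alpha_{-j}\partial_{\bar z}^jf(0)\big).
\]
Let $w_\alpha$ solve $(\Delta_0+\lambda^2q)w_\alpha=\ell_\alpha$ with $\partial_rw_\alpha=i\lambda w_\alpha$ on $\partial D_R$. Then $w_\alpha=O(|z|^{-m})$ off the origin, and Green's formula gives
\begin{equation}\label{green}
\ell_\alpha(U)=-\int_{\partial D_R}w_\alpha\phi .
\end{equation}
Take $\zeta\in C_c^\infty(D_{2r_1})$ equal to $1$ near $\overline{D_{r_1}}$. Caccioppoli's inequality and Lemma \ref{L:pole} show that
\begin{equation}\label{dual}
|\ell_\alpha(v)|=\Big|\int w_\alpha[\Delta_0,\zeta]v\Big|\lesssim\lambda^2\|w_\alpha\|_{\partial D_R}\|v\|_{D_{2r_1}}.
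\end{equation}

The map $\alpha\mapsto w_\alpha|_{\partial D_R}$ is injective. Indeed, if the trace vanishes, then $w_\alpha$ is supported at $0$ by unique continuation. If it were nonzero, the top order part of $\ell_\alpha$ would be a nonzero multiple of $\partial_z\partial_{\bar z}$, which is impossible. Hence there is a unique $\phi$ in the span of the conjugate traces $\bar w_\alpha|_{\partial D_R}$ such that
\[
-\int_{\partial D_R}w_\alpha\phi=\ell_\alpha(v)\qquad\text{for all }\alpha .
\]
It has the stated linearity and continuity, and \eqref{dual} gives $\|\phi\|_{\partial D_R}\lesssim\lambda^2\|v\|_{D_{2r_1}}$.

Let $U$ be the solution with data $\phi$. The bound on $U$ follows from \eqref{impedance}. By \eqref{green}, the pure derivatives of $U-v$ of order at most $m$ vanish at $0$. The first nonzero Taylor term of a solution is harmonic, so $\ord_0(U-v)>m$. Finally, we replace $U$ by its real part.
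\end{proof}

\section{The construction at a single frequency}\label{S:single}
We now prove Proposition \ref{P:single}. Put
\[
P=\Delta_g+\lambda^2+W+p\cdot\varphi,\qquad T_1=\{x:d(x,\partial\Omega)\leq\lambda^{-1}\}.
\]
For large $\lambda$, \eqref{gap} gives $\|(P+\kappa\mathbf 1_{T_0})^{-1}\|\leq2\lambda^{C_0}$. In $D_{2R}$, the equation $Pw=0$ has the form \eqref{flat}, with a coefficient which still satisfies \eqref{qbounds}. Near $\Gamma$ the operator $P$ does not depend on $p$.

\subsection{Gaussian beams}
By a beam along a geodesic we mean a function on an arbitrarily thin fixed Fermi tube, locally of the form $ae^{i\lambda\psi}$, where
\[
\psi=s+O(y^2),\qquad\im\psi\approx y^2,
\]
the amplitude $a$ is bounded in $C^\infty$, and $|a|\gtrsim1$ on $y=0$. We regard it as a function on $M$ by summing over the sheets of the tube. We use two classical facts.

First, since $\gamma$ is irrational, there are an unbounded set $\Lambda$ and beams $b_0$ along $\gamma$ with $(\Delta_g+\lambda^2)b_0=O(\lambda^{-\infty})$ for $\lambda\in\Lambda$ \cite{BL}, \cite{Ra1}. Second, along any geodesic segment and for every large $\lambda$, there is a beam annihilated by $\Delta_g+\lambda^2+W$ up to $O(\lambda^{-\infty})$ on the tube \cite{Ra2}. This is uniform for $W\in\mathcal B$, since $W$ enters only the lower order transport equations.

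We take all tubes disjoint from $\supp\varphi$ and $\overline{D_{2r_1}}$. We take the tube for $b_0$ disjoint also from $\overline{D_{2R}}$ and from the supports of the functions in $\mathcal B$. For $i=1,2,3$, take a beam along a slight extension of $\sigma_i$. Near each endpoint of $\sigma_i$, a branch of $\gamma$ crosses the tube transversally. We cut the beam off across that branch, in a layer of width $\lambda^{-1}$, and call the result $b_i$. Setting
\[
U_0=\re b_0,\qquad U_1=\re(b_1+b_2+b_3),
\]
we obtain bounded functions, independent of $p$, with
\begin{equation}\label{beams}
PU_0=O(\lambda^{-\infty}),\qquad PU_1=h_0+O(\lambda^{-\infty}).
\end{equation}
Here $h_0$ is supported in $T_0$ and $\|h_0\|\lesssim\lambda^2$. All the terms vanish on $D_{2r_1}$.

\begin{lemma}\label{L:thick}
There is a $\delta>0$ such that, for $i=0,1$ and $x\in T_i$, the ball $B(x,\lambda^{-1})$ contains a ball of radius $\delta\lambda^{-1}$ on which $|U_i|\geq\delta$.
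\end{lemma}

\begin{proof}
Rescale $B(x,\lambda^{-1})$ to the unit disc in normal coordinates $X$. Branches at distance more than $\lambda^{-1/3}$ from $x$ contribute $O(\lambda^{-\infty})$. Hence, uniformly on the disc,
\[
U_i=\sum_j\re\big(A_je^{i\xi_j\cdot X}\big)+o(1),
\]
where the $\xi_j$ are the unit tangents of the remaining branches. Their number and the $A_j$ are bounded. One branch passes within $O(\lambda^{-1/2})$ of $x$, so $\max|A_j|\gtrsim1$.

The self-intersections of the primitive geodesic $\gamma$ are transverse. By this and Lemma \ref{L:triangle}(3), the vectors $\pm\xi_j$ are uniformly separated. The sums above therefore lie in a compact subset of $C^1$ which does not contain $0$, and the lemma follows.
\end{proof}

We will place all sources in the sets
\[
\omega_0=\{|U_0|\geq\delta\},\qquad\omega_1=\{|U_1|\geq\delta\}\cap\overline{D_R}.
\]

\subsection{Moving the sources}
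The next lemma is the duality argument of \cite{RS}, applied at the scale of a wavelength.

\begin{lemma}\label{L:runge}
Fix $i\in\{0,1\}$ and $B\geq1$. Every $h\in L^2(T_i)$ can be written as
\[
h=Pv+h'+e,
\]
where $v\in H^2(M)$ and $e$ are supported within $3\lambda^{-1}$ of $T_i$, the function $h'$ is smooth and supported in $\omega_i$, and for every $j\geq0$,
\[
\|e\|\leq\lambda^{-B}\|h\|,\qquad\|v\|_{H^2}+\lambda^{-j}\|h'\|_{C^j}\lesssim_j\lambda^{CB}\|h\| .
\]
The decomposition is linear in $h$ and independent of $p$, and $C$ is independent of $B$ and $j$.
\end{lemma}

\begin{proof}
Cover $T_i$ by boundedly overlapping balls $G=B(x,\lambda^{-1})$ with $x\in T_i$. It suffices to treat $h$ supported in one of them, with $\eta=\lambda^{-B-1}$ in place of $\lambda^{-B}$. Let $G^*=B(x,3\lambda^{-1})$, and let $\mathcal H$ be the space of solutions of $Pw=0$ in $L^2(G^*)$. Let $\zeta$ be a bump function adapted to the ball from Lemma \ref{L:thick}.

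After rescaling $G^*$ to fixed size, $\lambda^{-2}P$ converges smoothly to $\Delta_0+1$. Interior propagation of smallness \cite[\S5]{ARRV} gives
\[
\|w\|_G\lesssim\|\zeta w\|^\vartheta\|w\|_{G^*}^{1-\vartheta},\qquad w\in\mathcal H,
\]
for a fixed $\vartheta\in(0,1)$. By Young's inequality,
\[
\|w\|_G^2\leq\eta^2\|w\|_{G^*}^2+\eta^{-C}\|\zeta w\|^2 .
\]
The right side is the square of a Hilbert norm on $\mathcal H$, for which the functional $w\mapsto\int hw$ has norm at most $\|h\|$. Let $w_0\in\mathcal H$ represent this functional, so that $\|w_0\|_{G^*}\leq\eta^{-1}\|h\|$. Set
\[
e=\eta^2w_0\mathbf 1_{G^*},\qquad h'=\eta^{-C}\zeta^2w_0 .
\]
Then $\|e\|\leq\eta\|h\|$, and interior elliptic estimates for $w_0$ give the bounds on $h'$.

By construction, $h-h'-e$ is orthogonal to $\mathcal H$ in $L^2(G^*)$. The operator $\Delta_0+1$ is bounded below from $H_0^2$ to $L^2$ on a disc. So the rescaled operators are uniformly bounded below, and $P$ maps $H^2_0(G^*)$ onto $\mathcal H^\perp$. This gives $v$, which we extend by zero.
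\end{proof}

Let $Y$ be the space of $f\in L^2(M)$ which vanish on $D_{2r_1}$.

\begin{lemma}\label{L:control}
There is a linear map $Y\ni f\mapsto(v,h)$ such that $h$ is smooth and supported in $\omega_0\cup\omega_1$,
\[
Pv=f+h,\qquad\ord_{x_0}v\geq\lambda r_1/7,
\]
and $\|v\|_{H^2}+\lambda^{-j}\|h\|_{C^j}\lesssim_j\lambda^C\|f\|$ for every $j\geq0$. It depends continuously on $p$ in the corresponding operator norms.
\end{lemma}

\begin{proof}
Put $v_1=(P+\kappa\mathbf 1_{T_0})^{-1}f$. Then $Pv_1=0$ in $D_{2r_1}$. Let $U$ be the solution in $D_R$ which Lemma \ref{L:jet} associates with $v_1$. Let $\chi$ be a mollification of $\mathbf 1_\Omega$, at scale comparable to $\lambda^{-1}$, which agrees with it outside $T_1$. The function $v_2=v_1-\chi U$ has the required vanishing order, and
\[
Pv_2=f+h_2,\qquad h_2=-\kappa\mathbf 1_{T_0}v_1-[\Delta_g,\chi]U .
\]
Here $h_2$ is supported in $T_0\cup T_1$. Elliptic estimates give $\|v_2\|_{H^2}+\|h_2\|\leq\lambda^{C_1}\|f\|$ for some $C_1$.

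Apply Lemma \ref{L:runge}, with $B=C_1+1$, to the two parts of $h_2$. We obtain $h_2=Pv_3+h_3+e$, where $v_3$ and $e$ vanish on $D_{2r_1}$. Thus
\[
P(v_2-v_3)=f+e+h_3 .
\]
The map $S:f\mapsto e$ acts on $Y$ with norm at most $2/\lambda$. Running the construction with $(\mathrm{Id}+S)^{-1}f$ in place of $f$ proves the lemma. Each step is continuous in $p$.
\end{proof}

\subsection{Proof of Proposition \ref{P:single}}
Let $A$ and $B$ be large constants, and put $\epsilon=\lambda^{-A}$. Apply Lemma \ref{L:runge}, with $i=0$ and this $B$, to the term $h_0$ in \eqref{beams}. Writing $h_0=Pv'+h'+e$, we have
\[
P(U_0+\epsilon U_1-\epsilon v')=\epsilon h'+f,\qquad f\in Y,\quad\|f\|\lesssim\epsilon\lambda^{2-B}.
\]
Let $(v,h)$ be given by Lemma \ref{L:control} for this $f$, and set
\[
u=U_0+\epsilon U_1-\epsilon v'-v,\qquad\text{so that}\qquad Pu=\epsilon h'-h .
\]
Then $Pu$ is smooth and supported in $\omega_0\cup\omega_1$, so $u$ is smooth. Near $x_0$ we have $u=-v$, and hence $\ord_{x_0}u\geq\lambda r_1/7$.

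It remains to absorb $Pu$ into a potential. The functions $U_0$, $v'$ and $h'$ vanish on $D_{2R}$. Since $H^2(M)\subset L^\infty(M)$, there is a $C$ independent of $A$ and $B$ such that
\begin{align*}
\|u-U_0\|_{L^\infty(M)}+\lambda^{-l}\|Pu\|_{C^l(M)}&\lesssim\lambda^{CB-A},\\
\|u-\epsilon U_1\|_{L^\infty(D_{2R})}+\lambda^{-l}\|Pu\|_{C^l(D_{2R})}&\lesssim\epsilon\lambda^{C-B}.
\end{align*}
Choose $B>C+3l$ and then $A>CB+3l$. For large $\lambda$, we have $|u|\geq\delta/2$ on $\omega_0$ and $|u|\geq\epsilon\delta/2$ on $\omega_1$. For $j\leq l$, elliptic estimates on balls of radius $\lambda^{-1}$ give $|\nabla^ju|\lesssim\lambda^j$ on $\omega_0$ and $|\nabla^ju|\lesssim\epsilon\lambda^j$ on $\omega_1$.

Define $V_p=-Pu/u$ on $\omega_0\cup\omega_1$, and $V_p=0$ elsewhere. This function is smooth, $(P+V_p)u=0$, and
\[
\|V_p\|_{C^l}\lesssim\lambda^{2l}\big(\lambda^{CB-A}+\lambda^{C-B}\big)=o(\lambda^{-l}).
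\]
Continuity in $p$ follows from Lemma \ref{L:control} and elliptic regularity. This proves the proposition, and with it Theorem \ref{T:main}. \qed

\section{Anosov metrics and generic doubling}\label{S:generic}
\begin{proof}[Proof of Corollary \ref{C:anosov}]
If $g$ is Anosov, then \cite[Theorem 1]{DJN} gives $\|e_\lambda\|_{D_r}\geq c_r\|e_\lambda\|$ for each small $r$. By Lemma \ref{L:zero}, this is incompatible with $\nu(g,x_0)>0$. The Anosov metrics form a $C^2$ open set, so none of them is a limit of the stated kind.

Conversely, suppose that $g$ is not Anosov. By a theorem of Ruggiero \cite{Ru}, the Anosov metrics are the $C^2$ interior of the set of metrics without conjugate points. Having conjugate points is a $C^2$ open condition. Hence each $C^2$ neighborhood of $g$ contains a nonempty open set with no Anosov metrics.

By the first main theorem of \cite{CM}, every metric in a $C^2$ open and dense set either is Anosov or has a closed geodesic whose Floquet multipliers lie on the unit circle. The bumpy metric theorem \cite{An} then gives a metric in our open set with an elliptic closed geodesic. After pulling back by a diffeomorphism close to the identity, this geodesic misses $x_0$, and Theorem \ref{T:main} applies. Finally, the sphere and the torus carry no Anosov metrics.
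\end{proof}

\begin{proof}[Proof of Theorem \ref{T:generic}]
Fix $x\in M$. The metrics with an elliptic closed geodesic missing $x$ are open and dense in $\cE$. Let $g_0$ be one of them, and let $\cU$ be the neighborhood from \S\ref{S:reductions} with $x_0=x$. For uniformly small $r$, we have $B(x,r)\subset D_{5r/4}$ and $D_{7r/4}\subset B(x,2r)$. Theorem \ref{T:main} and Lemma \ref{L:zero} therefore give $c',r_0>0$ and a dense set of $g\in\cU$ with eigenfunctions $u$, of arbitrarily large frequency $\lambda$, such that
\begin{equation}\label{strict}
\|u\|_{B(x,2r)}>e^{c'\lambda}\|u\|_{B(x,r)}
\end{equation}
for all $0<r\leq r_0$.

Let $\cU_j$ consist of the metrics in $\cU$ with a simple eigenvalue $\lambda^2>j^2$ whose eigenfunction satisfies \eqref{strict} for $1/j\leq r\leq r_0$. This set is open. To see that it is dense, we must make the eigenvalue of $u$ simple while changing $u$ only slightly. Choose a nonzero $\phi\in C_c^\infty(\{u\neq0\})$ with $\phi u\geq0$, and put $a=u^{-1}(\Delta_g+\lambda^2)\phi$. For $w$ in the eigenspace of $u$,
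\[
\int aw^2=\int\phi\,(\Delta_g+\lambda^2)\frac{w^2}u=2\int\phi u\,\Big|\nabla\frac wu\Big|^2 .
\]
By unique continuation, the kernel of this nonnegative form is $\RR u$. First order perturbation theory shows that, for small $\epsilon\neq0$, the metric $(1+\epsilon a)g$ has a simple eigenvalue near $\lambda^2$ whose eigenfunction tends to $u$ as $\epsilon\to0$. Thus $\cU_j$ is dense in $\cU$.

Every metric in $\bigcap_j\cU_j$ satisfies \eqref{genericdoubling} at $x$. The space of metrics is second countable, so this property holds on a residual subset of $\cE$. Intersecting over a countable dense set of points $x$ completes the proof.
\end{proof}

\end{document}
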